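\documentclass{amsart}

\usepackage{amsmath,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Wave breaking at small steepness]
{Wave breaking for the Whitham equation \\ from data of arbitrarily small steepness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth waves of arbitrarily small steepness can break in the Whitham equation, and in
its analogue with fractional dispersion of order $0<\alpha\leq1/2$. Steepness is measured in the
scale invariant H\"older norm. In fact an open and dense set of data in $L^2\cap C^{1-\alpha}$ leads
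to breaking. For fractional dispersion, moreover, every solution of negative energy breaks.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We are concerned with the breaking of waves governed by
\begin{equation}\label{E:main}
\partial_tu+\mathcal{M}\partial_xu+u\partial_xu=0,
\end{equation}
where $u=u(x,t)$ is real, $x\in\R$, and $\mathcal{M}$ is the Fourier multiplier with the symbol
\begin{equation}\label{def:m}
m(\xi)=\sqrt{\frac{\tanh\xi}{\xi}}\qquad\text{or}\qquad m(\xi)=|\xi|^{\alpha-1},\quad 0<\alpha\leq\frac12.
\end{equation}
For the former symbol we set $\alpha=1/2$. A solution \emph{breaks} if its maximal time of existence
$T_*$ is finite and
\[
\sup_{0\leq t<T_*}\|u(t)\|_{L^\infty}<\infty\qquad\text{while}\qquad
\int_0^{T_*}\inf_{x\in\R}\partial_xu(x,t)~dt=-\infty.
\]

\

The former symbol gives the equation that Whitham \cite{Whitham} put forward to describe the peaking
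and breaking of water waves. The latter gives, after the reflection $u(x)\mapsto-u(-x)$, the equation
with fractional dispersion of Hur and Tao \cite{HT}. For $\alpha=1/2$ it has the dispersion relation
of deep water.

Breaking for less singular kernels goes back to \cite{NS94,CE98}, and the blowup of a H\"older norm for
fractional dispersion to \cite{CCG,Hur12}. Hur and Tao \cite{HT} proved breaking for $0<\alpha<1/2$
when the datum is sufficiently steep, and Hur \cite{Hur17} did so for the Whitham equation. Shorter
proofs and wider criteria are found in \cite{SW,BNR}. Yang \cite{Yang}, for $\alpha=0$, and Oh and
Pasqualotto \cite{OP}, for all $0\leq\alpha<1$, constructed singularities modelled on those of the
Burgers equation. Numerical experiments are reported in \cite{KS}.

\

To our knowledge, every known breaking theorem for \eqref{E:main}--\eqref{def:m} starts from a datum
for which the nonlinearity already dominates the dispersion. The competition between the two is
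measured by
\[
[\phi]_{1-\alpha}=\sup_{x\neq y}\frac{|\phi(x)-\phi(y)|}{|x-y|^{1-\alpha}},
\]
which we call the \emph{steepness} of $\phi$. It compares the variation of the velocity over a
distance $r$ with the phase speed $r^{1-\alpha}$ of waves of that length. For a gravity wave in deep
water, this ratio is the amplitude times the wave number. Unlike the slope of $\phi$, it is invariant
under the scaling
\begin{equation}\label{E:scaling}
u(x,t)\mapsto\lambda^{\alpha-1}u(\lambda x,\lambda^\alpha t)
\end{equation}
of the fractional equation. The highest traveling wave of the Whitham equation has exactly this
regularity \cite{EW}. If the steepness is small, then the datum is weakly nonlinear at every
place and at every scale. It is natural to ask whether there is a steepness below which waves do not
break. We show that there is none. Let
\[
\|\phi\|_*=\|\phi\|_{L^2}+[\phi]_{1-\alpha}.
\]

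\begin{theorem}[Wave breaking at small steepness]\label{thm:gentle}
Let $m$ be as in \eqref{def:m} and let $T>0$. There is a subset of $H^\infty(\R)$, open and dense with
respect to $\|\cdot\|_*$, such that for every $\phi$ in it the solution of \eqref{E:main} with
$u(x,0)=\phi(x)$ breaks before the time $T$. In particular, for every $\delta>0$ there is
$\phi\in H^\infty(\R)$ with
\[
\|\phi\|_{L^2}+\|\phi\|_{L^\infty}+[\phi]_{1-\alpha}<\delta
\]
whose solution breaks.
\end{theorem}

For fractional dispersion we may apply \eqref{E:scaling} with $\lambda$ small. We then obtain breaking
data for which the steepness, the slope and any finite number of higher derivatives are all
arbitrarily small.

The proof rests on a virial identity. The identity also yields a criterion, in the spirit of Glassey
\cite{Glassey}, that involves no derivative of the datum.

\begin{theorem}[Wave breaking at negative energy]\label{thm:energy}
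Let $m(\xi)=|\xi|^{\alpha-1}$ and $0<\alpha\leq1/2$. Assume that
$\phi\in H^\infty(\R)\cap\dot H^{(\alpha-1)/2}(\R)$ satisfies
\[
E(\phi):=\frac12\|\mathcal{M}^{1/2}\phi\|_{L^2}^2+\frac16\int^\infty_{-\infty}\phi^3~dx<0.
\]
Then the solution of \eqref{E:main} with $u(x,0)=\phi(x)$ breaks, and
\[
T_*\leq C(\alpha)\big(\|\phi\|_{L^2}^4/|E(\phi)|\big)^{\alpha/(2-\alpha)}.
\]
\end{theorem}

A wave of small steepness must pass through a regime where neither the nonlinearity nor the dispersion
is a perturbation. We do not follow the solution there. Instead we show that a train of short waves
must break if a smooth flow compresses it by a large factor, and nearly monotonically. Otherwise
the virial identity would make its energy grow too slowly compared with its mass. We then produce the
compression from small pulses at widely separated scales, which focus at the same point.

The steepening of short waves on long ones is classical \cite{LHS}. Compression drives the growth of
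Sobolev norms in \cite{LMMT}, and layers at separated scales are used for the Euler equations in
\cite{CMZ}. Our virial identity is of the K\'arm\'an--Howarth type; see \cite{GJO} for related
identities for the Burgers equation. The pulses are built as in the theory of modified wave operators
\cite{Ozawa}, and their stability is proved by the modified energy method of \cite{HITW}
(see also \cite{EWang}).

\

The amplitude and the slope of our data are not small at the same time, and we do not decide whether
data that are small in $W^{1,\infty}$ may break. Nor do we treat $1/2<\alpha<1$. The restriction on
$\alpha$ enters mainly in Lemma~\ref{lem:virial} and Lemma~\ref{lem:stability}.

\section{Proof of Theorem \ref{thm:gentle}}\label{sec:gentle}

Throughout, $\sigma=1-\alpha$, $\Lambda=\sqrt{-\partial_x^2}$, $\omega(\xi)=\xi m(\xi)$ and
$\omega_0(\xi)=\xi|\xi|^{-\sigma}$. Let $\LL$ and $\LL_0$ be the multipliers with the symbols
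$i\omega$ and $i\omega_0$. We write $\|\cdot\|_p$ for the $L^p$ norm, and $w_j$, $j\in\mathbb{Z}$, for
the Littlewood--Paley pieces of $w$.

By the energy method, a datum in $H^\infty$ gives rise to a unique maximal solution of \eqref{E:main} in
$H^\infty$. It depends continuously on the datum, conserves the $L^2$ norm, and continues as long as its
$H^2$ norm is bounded. Since $\frac{d}{dt}\|u_{xx}\|_2^2=-5\int u_xu_{xx}^2$, it follows that
$\int_0^{T_*}\inf u_x~dt=-\infty$ whenever $T_*<\infty$. By the next lemma, which adapts Oleinik's
one-sided estimate, $T_*<\infty$ therefore implies breaking.

\begin{lemma}\label{lem:bounded}
$\|u(t)\|_\infty\leq C(1+\|u(0)\|_*)$ for all $t\in[0,T_*)$.
\end{lemma}

\begin{proof}
Let $t_1<T_*$, $A=\sup_{t\leq t_1}\|u(t)\|_\infty$, $\beta=1+\sigma/2$ and
\[
D[u](x,r)=\int_x^{x+r}u-\int_{x-r}^xu\qquad\text{for $r>0$}.
\]
Note that $|D[\LL u]|\leq CA\sum_j\min(2^{-j},r^22^j)2^{j\alpha}\leq C_1Ar^\sigma$. Let
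$K=1+[u(0)]_{\sigma/2}+2\sqrt{C_1A}$. We claim that $D=D[u]<Kr^\beta$ for $t\in[0,t_1]$. This is
true at $t=0$, and $r^{-\beta}D\to0$ uniformly as $r\to0$, $r\to\infty$ or $|x|\to\infty$.
At a first point of contact, $D_x=0$, $D_r=\beta Kr^{\sigma/2}$ and $D_t\geq0$. Let
$u_\pm=u(x\pm r)$. Then $D_x=u_+-2u+u_-$ and $D_r=u_+-u_-$, whence
\[
D_t=-\tfrac12(u_+^2-2u^2+u_-^2)-D[\LL u]=-\tfrac14D_r^2-D[\LL u]<0.
\]
This contradiction proves the claim.

Consequently the average of $u$ over $[x-r,x]$ exceeds that over $[x-2r,x]$ by at most $Kr^{\sigma/2}$.
Likewise the average over $[x,x+2r]$ exceeds that over $[x,x+r]$ by at most $Kr^{\sigma/2}$. Summing over
$r=2^{-n}$, $n\geq1$, we find that $A\leq\|u(0)\|_2+CK$. Since $[u(0)]_{\sigma/2}\leq C\|u(0)\|_*$, this
bounds $A$.
\end{proof}

\subsection*{A virial identity}

For a real $w\in H^\infty\cap\dot H^{-\sigma/2}$, let $d=\LL_0^{-1}w$, and note that $\widehat d\in L^1$. Let
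\begin{gather*}
M=\int w^2,\qquad G=\|\Lambda^{-\sigma/2}w\|_2^2,\qquad I=\int w^3,\qquad N=\int|w|^3,\\
E=\frac12G+\frac16I,\qquad F=\int w^2d,\qquad
Q=\frac{c_\sigma}{12}\iint\frac{(w(x)-w(y))^4}{|x-y|^{1+\sigma}}~dxdy.
\end{gather*}
Here $c_\sigma=\Gamma(1+\sigma)\sin(\pi\sigma/2)/\pi>0.19$ is the constant in the singular integral
representation of $\Lambda^\sigma$.

\begin{lemma}\label{lem:virial}
The derivative of $3F$ in the direction $-ww_x-\LL_0w$ equals $3Q-I+R$, where
$|R|\leq5\sqrt{GQ}$. In particular,
\begin{equation}\label{I:virial}
3Q-I+R\geq\tfrac12(G+Q)-6E.
\end{equation}
\end{lemma}

\begin{proof}
Since $d_x=\Lambda^\sigma w$, the derivative of $F$ in the direction $-ww_x$ is
$\frac23\langle w^3,\Lambda^\sigma w\rangle-\frac12\langle w^2,\Lambda^\sigma w^2\rangle$. This is $Q$,
because
\[
\tfrac23(a^3-b^3)(a-b)-\tfrac12(a^2-b^2)^2=\tfrac16(a-b)^4.
\]
As a cubic form on $\xi_1+\xi_2+\xi_3=0$, $3F$ has the symbol $\sum1/(i\omega_0(\xi_j))$. Its derivative
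in the direction $-\LL_0w$ is therefore $-I+R$, where
\[
R=\frac{1}{4\pi^2}\iint p\,\widehat w(\xi_1)\widehat w(\xi_2)\widehat w(\xi_3)~d\xi_1d\xi_2,\qquad
p=1-\sum_j\omega_0(\xi_j)\sum_j\frac{1}{\omega_0(\xi_j)}.
\]
Up to a permutation and a real factor, $(\xi_1,\xi_2,\xi_3)=(z,1-z,-1)$ for some $z\in(0,1)$. With
$a=z^\alpha$ and $b=(1-z)^\alpha$,
\[
p(z)=(a+b)(a^{-1}-1)(b^{-1}-1)=(1-a)(b^{-1}-1)+(1-b)(a^{-1}-1).
\]
This increases with $\alpha$, and for $\alpha=1/2$ it equals $ab(a+b)/((1+a)(1+b))\leq ab/2$. Moreover,
\[
z(1-z)\frac{p'}{p}=\frac{\alpha z}{1-b}-\frac{\alpha(1-z)}{1-a}+\alpha\frac{a(1-z)-bz}{a+b}.
\]
The first two fractions lie in $[\alpha,1]$ and the last term lies in $[-\alpha,\alpha]$, so that
$z(1-z)|p'|\leq p$. Hence $f(z)=(1-z)p(z)$ satisfies
\begin{equation}\label{I:f}
|zf'(z)|\leq2p(z)\leq\sqrt{z(1-z)}.
\end{equation}

Let $r=|\xi_1-\xi_2|/|\xi_3|$. Let $\chi(r)=3f(2/(1+r))$ for $r\geq1$, and $\chi(r)=0$ for $r<1$. Its
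symmetrization is $f(z)+f(1-z)=p(z)$, and hence we may replace $p$ by $\chi(r)$ in $R$. By Fourier inversion,
\[
\chi(r)=\int_0^\infty(\cos\theta-\cos r\theta)g(\theta)\frac{d\theta}{\theta},\qquad\text{where}\quad
g(\theta)=\frac2\pi\int_0^\infty\chi'(r)\sin r\theta~dr.
\]
The inequality $\int_0^\infty g^2\theta^{-\nu}\leq2^\nu\frac2\pi\int_0^\infty r^\nu(\chi')^2$ for the sine
transform holds for $\nu=0$ by Plancherel's theorem and for $\nu=2$ by Hardy's inequality. It holds
for $\nu=\alpha$ by interpolation. Substituting $z=2/(1+r)$ and using \eqref{I:f}, we arrive at
\[
\int_0^\infty g^2\theta^{-\alpha}d\theta\leq\frac{9\cdot4^\alpha}{\pi}\int_0^1(zf')^2z^{-\alpha}dz
\leq\frac{18}{\pi}\int_0^1z^{1/2}(1-z)~dz=\frac{24}{5\pi}<\frac{25}{16}.
\]
The quadratic expression $S_h=(w(\cdot+h)-w(\cdot-h))^2$ has the symbol $2(\cos\xi_3h-\cos r\xi_3h)$.
Consequently
\[
R=\frac12\int_0^\infty\langle S_h,g(h\Lambda)w\rangle\frac{dh}{h}.
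\]
Note that
\[
\int_0^\infty\|S_h\|_2^2\frac{dh}{h^{1+\sigma}}=\frac{6\cdot2^\sigma}{c_\sigma}Q\leq64Q
\quad\text{and}\quad
\int_0^\infty\|g(h\Lambda)w\|_2^2h^{\sigma-1}dh\leq\frac{25}{16}G.
\]
The Cauchy--Schwarz inequality yields $|R|\leq5\sqrt{GQ}$. Lastly, \eqref{I:virial} follows from
$I=6E-3G$.
\end{proof}

\begin{lemma}\label{lem:ineq}
For all $L>0$,
\begin{gather}
N\leq C\sqrt{GQ},\qquad\|w\|_4^4\leq C(L^\sigma Q+L^{-1}M^2),\label{I:N}\\
\int w^2|d|\leq C\big(L^\alpha(N+G)+L^{2\alpha-2}M^2\big).\label{I:F}
\end{gather}
If $f$ is bounded and Lipschitz, then, for $\LL$ and for $\LL_0$ alike,
\begin{equation}\label{I:comm}
|\langle v,[\LL,f]w\rangle|\leq C\|f'\|_\infty\|v\|_{\dot H^{-\sigma/2}}\|w\|_{\dot H^{-\sigma/2}}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\sum2^{-j\sigma}\|w_j\|_2^2\leq CG$ and $\sum2^{j\sigma}\|w_j\|_4^4\leq CQ$. Let
$A=\sup_j2^{-j\sigma/2}|w_j|$ and $B=\sup_j2^{j\sigma/4}|w_j|$. Then
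$|w|\leq\sum|w_j|\leq CA^{1/3}B^{2/3}$ pointwise, and the first inequality follows. For the next two we
split at the frequency $1/L$ and use Bernstein's inequality. In particular, the high frequency part of $d$
is bounded by $CL^\alpha\|w\|_3$ in $L^3$, and the low frequency part by $CL^{3\alpha/2-1}G^{1/2}$ in
$L^\infty$. Lastly,
\[
|\langle v_i,[\LL,f]w_j\rangle|\leq C\|f'\|_\infty2^{-\sigma\max(i,j)}\|v_i\|_2\|w_j\|_2.
\]
For $|i-j|\leq3$ this is the usual kernel bound for a commutator. Otherwise only the frequencies of $f$
comparable to $2^{\max(i,j)}$ contribute. Schur's test gives \eqref{I:comm}.
\end{proof}

\subsection*{Compression}

Let $U$ be a solution of \eqref{E:main} on $[0,T]$, and let $X$ be a characteristic, $X'=U(X,t)$. Let
\[
\gamma(t)=-U_x(X(t),t),\qquad\KK(U,X)=\int_0^T\Psi(\gamma)~dt,\qquad\Psi(\gamma)=\gamma_+-\kappa\gamma_-,
\]
where $\gamma_\pm=\max(\pm\gamma,0)$. The constant $\kappa\geq1$ depends only on $\alpha$, and it is chosen
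at the end of the proof of the next proposition. We fix a nonzero $\chi\in C_c^\infty(-1,1)$.

\begin{proposition}\label{prop:break}
For each $\delta\in(0,1)$ there is $K(\delta)$ with the following property. Let $T'>T$, let $U$ be a
solution on $[0,T']$ with $\KK(U,X)>K(\delta)$, and let
\[
\phi_k=U(0)+\delta k^{-1-\sigma}\partial_x\Big(\chi\Big(\frac{x-X(0)}{\ell}\Big)\sin kx\Big),
\qquad\ell=k^{-1/4}.
\]
If $k$ is sufficiently large, then $T_*\leq T'$ for every datum $\phi\in H^\infty$ with
$\|\phi-\phi_k\|_*<k^{-10}$.
\end{proposition}

\begin{proposition}\label{prop:pulse}
There is $\epsilon_*>0$, depending only on $\alpha$, with the following property. For every solution
$U$ on $[0,T]$, every characteristic $X$ and every $\delta>0$, there are a solution $\widetilde U$ on
$[0,T]$ and a characteristic $\widetilde X$ of it such that
\[
\|\widetilde U(0)-U(0)\|_*<\delta\qquad\text{and}\qquad\KK(\widetilde U,\widetilde X)\geq\KK(U,X)+\epsilon_*.
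\]
\end{proposition}

Theorem~\ref{thm:gentle} follows from these. Indeed, let a datum $\phi$ and $\delta\in(0,1)$ be given. Take
$T$ smaller than both its time of existence and the time in the theorem. Finitely many applications of
Proposition~\ref{prop:pulse} yield $U$ and $X$ with $\|U(0)-\phi\|_*<\delta$ and $\KK(U,X)>K(\delta)$. We
apply Proposition~\ref{prop:break} with $T'$ slightly larger than $T$. Since
$\|\phi_k-U(0)\|_*\leq C\delta$, there is an open ball of breaking data within distance $C\delta$ of $\phi$.

\begin{proof}[Proof of Proposition \ref{prop:break}]
Suppose on the contrary that, for a sequence $k\to\infty$, there are such data whose solutions $u$ exist on
$[0,T']$. We split $\phi-\phi_k$ smoothly at unit frequency and add its low frequency part to $U(0)$. This
replaces $U$, $X$, $\gamma$ by sequences that converge to them, and we keep the notation. Then $w=u-U$ solves
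\begin{equation}\label{E:w}
w_t+(Uw)_x+ww_x+\LL w=0.
\end{equation}
Moreover $w=\psi_x$, where $\psi\in H^\infty$ solves $\psi_t+U\psi_x+\frac12w^2+\LL\psi=0$.

Below, $C$ and $c$ may depend on $U$, $T'$ and $\delta$, but not on $k$. Numbered constants depend only on
$\alpha$. Let
\[
Y=G+Q,\qquad Z_0=\delta^2k^{-3\sigma}\ell,\qquad Z(t)=Z_0+\int_0^tY.
\]
We call a quantity \emph{negligible} if it is bounded by $k^{-c}(Y+Z)$ on $[0,T']$ for large $k$. Initially,
\begin{equation}\label{I:initial}
C_1^{-1}k^\sigma Z_0\leq M(0)\leq C_1k^\sigma Z_0,\qquad G(0)+N(0)\leq C_1Z_0,\qquad
\|\psi(0)\|_2^2\leq C_1k^{-1}Z_0.
\end{equation}
Since $M'=-\int U_xw^2$, it follows that $M\leq CM(0)$. Since
\[
\frac{d}{dt}\|\psi\|_2^2\leq C\|\psi\|_2^2+\|\psi\|_\infty M\leq C\|\psi\|_2^2+CM^{5/3},
\]
we deduce that
\begin{equation}\label{I:small}
M^{3/2}+\|\psi\|_2^2\leq C\ell^{1/2}Z_0\qquad\text{and}\qquad M^2\leq C\ell Z_0.
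\end{equation}
Taking $L=\ell^{1/2}$ in Lemma~\ref{lem:ineq}, we find that $\|w\|_4^4\leq C\ell^{1/4}(Y+Z)$, that
$\int w^2|d|$ is negligible, and that $F(0)=o(Z_0)$.

\

We first show that $w$ stays near $X$. If $f_t+Uf_x=0$, then
\[
\frac{d}{dt}\int fw^2=-\int U_xfw^2+\frac23\int f_xw^3+\langle w,[\LL,f]w\rangle.
\]
For $r\geq\ell$, let $f(\cdot,0)$ vanish for $|x-X(0)|\leq r$ and increase to $1$ at $|x-X(0)|=2r$. Let
$\Sigma_r(t)$ be the image of $[X(0)-2r,X(0)+2r]$ under the flow of $U$. Then \eqref{I:N} and
\eqref{I:comm} imply that
\begin{equation}\label{I:outside}
\int_{\R\setminus\Sigma_r(t)}w^2\leq CZ/r.
\end{equation}
Let $\rho=\ell^{1/16}$. We write $w=w^{in}+w^{out}$, where $w^{out}=(\zeta\psi)_x$ and the cutoff $\zeta$
vanishes for $|x-X|\leq\rho/2$ and equals $1$ for $|x-X|\geq\rho$. By \eqref{I:small} and
\eqref{I:outside}, $\|w^{out}\|_2^2\leq CZ/\rho$. Therefore
\[
\|w^{out}\|_{\dot H^{-\sigma/2}}^2\leq\|w^{out}\|_2^{2-\sigma}\|\psi\|_2^\sigma\leq C\ell^{1/16}Z
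\quad\text{and}\quad
\int_{|x-X|\geq\rho}|w|^3\leq\|w^{out}\|_2\|w\|_4^2
\]
are negligible.

\

We claim that, up to negligible terms,
\begin{equation}\label{E:system}
E'=\gamma\Big(2E-\Big(1-\frac\alpha2\Big)G\Big)\qquad\text{and}\qquad3F'=3Q-I+R.
\end{equation}
The terms $ww_x+\LL_0w$ in \eqref{E:w} leave $E$ unchanged, and Lemma~\ref{lem:virial} describes their
effect on $F$.

The operator $\mathcal{B}=\LL-\LL_0$ vanishes except for the Whitham equation. In that case
$\mathcal{B}$ and $\LL_0^{-1}\mathcal{B}$ map $L^2$ to $L^2\cap L^\infty$, and $\|d\|_4\leq CG^{1/2}$. Hence
$\mathcal{B}w$ contributes $O(M^{3/2}+MG^{1/2})$ to $E'$ and $F'$, which is negligible.

The term $(Uw)_x$ contributes $-\int U_xw^2d+\int w^2[U,\Lambda^\sigma]w$ to $F'$. The kernel of
the commutator is bounded by $C\min(|x-y|,1)|x-y|^{-1-\sigma}$. Splitting it at $|x-y|=\ell^{1/2}$, we
bound the latter integral by $C(\ell^{\alpha/2}N+\ell^{-1/4}M^{3/2})$. Both integrals are thus negligible.

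The same term contributes $\frac12\langle w,[U,\LL_0]w\rangle-\frac13\int U_xw^3$ to $E'$. Note that
$|U_x+\gamma|\leq C\rho$ for $|x-X|\leq\rho$. Hence the second term is $\gamma I/3$, up to a negligible
one. In the first term, \eqref{I:comm} allows us to replace $w$ by $w^{in}$, and then $U$ by $-\gamma x$.
Since $[x,\LL_0]=-\alpha\Lambda^{-\sigma}$, it becomes $\alpha\gamma G/2$. As $I=6E-3G$, this proves
\eqref{E:system}.

\

Next we show that $Z(T)\leq CZ_0$. The first equation in \eqref{E:system} implies that $|E|\leq CZ$. The
second equation and \eqref{I:virial} then imply that
\begin{equation}\label{I:Z}
Z\leq CP+C|F|,\qquad\text{where}\quad P(t)=Z_0+\int_0^tZ.
\end{equation}
By Lemma~\ref{lem:bounded}, $N\leq CM$. Moreover $G\leq M+\|\psi\|_2^2$. Hence $|F|\leq C$ by
\eqref{I:F}, and \eqref{I:Z} gives the crude bound $Z(T')\leq C$. On the other hand, $F$ is negligible, so
that $P'\leq CP+k^{-c}P''$. Suppose that $P'>2CP$ at some time in $[0,T]$. Then $P''\geq\frac12k^cP'$ as
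long as $P'>2CP$, and hence both inequalities persist up to $T'$. It follows that
$Z(T')\geq Z_0\exp(\frac12k^c(T'-T))$, which contradicts the crude bound. Therefore $P'\leq2CP$ on
$[0,T]$, and $Z(T)\leq CZ_0$.

\

To conclude, we pass to a subsequence along which $E/Z_0$ converges pointwise and boundedly on $[0,T]$ to
a function $e$, and $G~dt/Z_0$ converges weakly to a measure $g$. Let $\theta\geq0$ be smooth on $[0,T]$
and vanish near $T$. The second equation in \eqref{E:system} shows that $\int\theta(3Q-I+R)=o(Z_0)$.
Using \eqref{I:virial} and $|I|+|R|\leq C_2\sqrt{GQ}$, we arrive at
\begin{equation}\label{I:comparable}
\int\theta Y\leq12\int\theta E+o(Z_0)\qquad\text{and}\qquad\int\theta E\leq C_3\int\theta G+o(Z_0).
\end{equation}
Thus $g$ is a bounded function on $[0,T)$, and $e/C_3\leq g\leq12e$. Let
$J(t)=\exp(-\int_0^t\gamma)$ and $\kappa=24C_3$. By the first equation in \eqref{E:system}, $e$ is
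Lipschitz on $[0,T)$ and
\[
(J^2e)'=-\Big(1-\frac\alpha2\Big)\gamma J^2g\leq-\frac{1}{2C_3}\Psi(\gamma)J^2e.
\]
Consequently $J^2e(T-)\leq C_1\exp(-\KK(U,X)/2C_3)$.

On the other hand, \eqref{I:outside} shows that the mass of $w$ outside $\Sigma_\ell(t)$ is at most
$CZ_0/\ell=o(M(0))$. Hence $M=(J^{-1}+o(1))M(0)$. Since $|\Sigma_\ell(t)|=4\ell(J+o(1))$, H\"older's
inequality and \eqref{I:initial} yield $N\geq\delta J^{-2}Z_0/C_4$ for large $k$. By \eqref{I:N} and
\eqref{I:comparable}, $J^2e\geq\delta/C_5$ on $[0,T)$. This is a contradiction if we take
$K(\delta)=2C_3\log(C_1C_5/\delta)$.
\end{proof}

\subsection*{Pulses}

It remains to prove Proposition~\ref{prop:pulse}. We extend $U$ and $X$ to $[-\tau,T]$ for some $\tau>0$.
For $\lambda>0$ small, let $h=\lambda^\alpha$ and
\[
\widetilde U(x,t)=U(x,t)+\lambda^\sigma w(y,s),\qquad y=\frac{x-X(t)}{\lambda},\qquad s=\frac{t-T}{h}.
\]
Then $\widetilde U$ solves \eqref{E:main} if and only if
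\begin{equation}\label{E:pulse}
w_s+(Vw)_y+ww_y+\LL_\lambda w=0.
\end{equation}
Here $\LL_\lambda$ has the symbol $i\omega_\lambda(\xi)=ih\omega(\xi/\lambda)$, and
\[
V=\lambda^{-\sigma}(U(X+\lambda y,t)-U(X,t)),\qquad\text{so that}\quad
\|\partial_y^jV\|_\infty\leq C_jh\quad\text{for $j\geq1$}.
\]
Note that $|s|\leq C/h$. We also allow $\lambda=0$, by which we mean that $h=0$, $V=0$ and
$-\infty<s\leq0$. Constants are uniform for small $\lambda\geq0$ and for the amplitude
$\epsilon\in(0,1]$ introduced below. They may depend on $U$, except when $\lambda=0$.

\

We begin with a linear wave. Let $W^{lin}$ be a real solution of $W^{lin}_s+\LL_0W^{lin}=0$ whose Fourier
transform lies in $C_c^\infty(\R\setminus\{0\})$. The function $s\mapsto W^{lin}_y(0,s)$ may be any real
function with Fourier transform in that class. Such functions are dense among the $L^1$ functions of
mean zero. We approximate one that is negative for $s<0$ and positive for $s>0$, and thereby fix
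$W^{lin}$ so that
\begin{equation}\label{I:linear}
\int_{-\infty}^0\Psi(-W^{lin}_y(0,s))~ds=3.
\end{equation}
By stationary phase, there is $A\in C_c^\infty(0,\infty)$ such that
\begin{equation}\label{E:far}
W^{lin}-2\operatorname{Re}\partial_y\big(|s|^{-1/2}A(\eta)e^{i(\eta y-\omega_0(\eta)s)}\big)\to0
\quad\text{in $L^2$ as $s\to-\infty$},
\end{equation}
where $\eta>0$ is determined by $y=s\omega_0'(\eta)$.

For $\eta$ in a compact interval of $(0,\infty)$ around the support of $A$, consider the rays
\[
\dot y=V+\omega_\lambda'(\xi),\qquad\dot\xi=-V_y\xi,\qquad(y,\xi)|_{s=0}=(0,\eta).
\]
In the variables $hs$ and $hy$ this system converges smoothly, as $\lambda\to0$, to the one with
$V=-\gamma hy$ and $\omega_0$. For the latter, $\xi/\eta$ and $\eta^\sigma y/s$ are positive smooth functions
of $t$ alone. Hence, for small $\lambda$, the functions $\xi$, $y/s$ and $-\partial_\eta y/s$ are uniformly
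smooth in $(hs,\eta)$ and bounded below by a positive constant. The rays thus foliate a beam, on which
$|y|\asymp|s|$. The action $\Phi=\int_0^s(\xi\omega_\lambda'(\xi)-\omega_\lambda(\xi))$ satisfies there
\[
\Phi_y=\xi,\qquad D\Phi+\omega_\lambda(\Phi_y)=0,\qquad|\partial_{s,y}^\beta\Phi|\leq C_\beta|s|^{1-|\beta|},
\]
where from now on $D=\partial_s+V\partial_y$.

For $s\leq-1$, we write $f\lesssim g$ if $f\leq C\epsilon g\log^C(2|s|)$. Let $\Sy^\mu$ be the class of
functions supported on the rays with $\eta\in\operatorname{supp}A$, and $\NN^\mu$ the class of functions of
$y\in\R$, that satisfy, respectively,
\[
|D^i\partial_y^ja|\lesssim|s|^{-\mu-i-j}\qquad\text{and}\qquad
\|D^i\partial_y^jb\|_2\lesssim|s|^{1/2-\mu-i-j}\qquad\text{for all $i,j\geq0$}.
\]
Note that $\Sy^\mu\subset\NN^\mu$, and that the orders add under multiplication. In the coordinates
$(s,\eta)$, the condition for $\Sy^\mu$ reads $|(s\partial_s)^i\partial_\eta^ja|\lesssim|s|^{-\mu}$.

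\begin{lemma}\label{lem:mean}
If $f\in\NN^\mu$ and $\mu\geq1$, then there is $b\in\NN^\mu$ such that
$b_s+(Vb)_y+\LL_\lambda b=f_y$ for $-T/h\leq s\leq-1$, and
\begin{equation}\label{I:mean}
\|D^i\partial_y^jb\|_\infty\lesssim|s|^{-\mu-1/4-i-j}\qquad\text{for all $i,j\geq0$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal{P}=\LL_\lambda+V_y$. Let $g$ be $f_y$ times a smooth function of $t$ that vanishes near
$-\tau$ and equals $1$ for $t\geq0$. We solve $(D+\mathcal{P})b=g$ with $b=0$ near $t=-\tau$. For
$\lambda=0$ we take $g=f_y$ and integrate from $s=-\infty$.

For real $j\geq0$ let $|b|_j=\|(\lambda^2-\partial_y^2)^{j/2}b\|_2$. This is a multiple of the $H^j$ norm
in the variable $x$. Since $\lambda\leq C/|s|$, it may replace $\|\partial_y^jb\|_2$ in the definition of
$\NN^\mu$. In the original variables, $D=h(\partial_t+U\partial_x)$ and $\mathcal{P}=h(\LL+U_x)$. Moreover
$\LL$ is a pseudodifferential operator of order $\alpha$ plus a smoothing operator. Hence the $i$-fold
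commutator $\mathcal{P}_i$ of $D$ with $\mathcal{P}$ satisfies $|\mathcal{P}_ib|_j\leq Ch^i|b|_{j+\alpha}$,
and
\[
|b|_{j+\alpha}\leq C(|\mathcal{P}b|_j+h|b|_j),\qquad\frac{d}{ds}|b|_j\leq Ch|b|_j+|(D+\mathcal{P})b|_j.
\]
Let $B_n=\sum_{i\leq n}h^{n-i}|D^ib|_j$. Define $B_n^+$ likewise with $j+\alpha$ in place of $j$, and
$\Gamma_n$ with $g$ in place of $b$. Applying $D^n$ to the equation, we find that
\[
|(D+\mathcal{P})D^nb|_j\leq\Gamma_n+ChB_{n-1}^+,
\]
where $B_{-1}^+=0$. By induction on $n$, it follows that $B_n^+\leq C(B_{n+1}+\Gamma_n)$, and in turn that
$\frac{d}{ds}B_n\leq ChB_n+C\Gamma_n$. Since $\Gamma_n\lesssim|s|^{-1/2-\mu-n-j}$, we obtain
\[
B_n\lesssim|s|^{1/2-\mu-n-j}\qquad\text{and}\qquad B_n^+\lesssim|s|^{-1/2-\mu-n-j}.
\]
The latter, with $j+\sigma$ in place of $j$, improves the bound for $|D^nb|_{j+1}$ by the factor
$|s|^{-\sigma}$. Since $\|b\|_\infty^2\leq\|b\|_2\|b_y\|_2$ and $\sigma\geq1/2$, we arrive at \eqref{I:mean}.
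\end{proof}

Let $\XX^n$ be the space with the norm $\|p(-i\partial_y)^{1/2}v\|_2$, where now
$p(\xi)=|\xi|^{-1}+\xi^{2n}$.

\begin{lemma}\label{lem:wkb}
For $\mu=\frac34,1,\frac54,\dots$, there is a finite sum
\[
w^\mu=2\operatorname{Re}\partial_y\sum_{l\geq1}a_le^{il\Phi}+b
\]
that solves \eqref{E:pulse} for $-T/h\leq s\leq-1$ up to an error whose $\XX^{10}$ norm is
$\lesssim|s|^{-\mu}$. Here $a_1-a_1^0\in\Sy^{3/4}$ and $a_2-a_2^0\in\Sy^{5/4}$, where $a_1^0$ and $a_2^0$ are
given in \eqref{def:a}. Moreover $a_l\in\Sy^{5/4}$ for $l\geq3$, and $b\in\NN^1$ satisfies \eqref{I:mean}
with the order $1$.

As $\lambda\to0$, $w^\mu$ converges locally to the function constructed for $\lambda=0$. For $\lambda=0$
and $\mu\geq6$, $\|w^\mu-w^6\|_{\XX^{10}}\leq C|s|^{-4}$.
\end{lemma}

\begin{proof}
For $a\in\Sy^\nu$ and $l\geq1$, stationary phase gives
\[
(D+\LL_\lambda)(ae^{il\Phi})=(i\Delta_la+\mathcal{T}_la+r)e^{il\Phi},\qquad r\in\Sy^{\nu+2},
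\]
up to a remainder that decays in $H^{11}$ like any prescribed power of $|s|$. We disregard such remainders.
Here $\Delta_l=\omega_\lambda(l\xi)-l\omega_\lambda(\xi)$, which is bounded away from zero for $l\geq2$, and
\[
\mathcal{T}_la=Da+\omega_\lambda'(l\xi)a_y+\tfrac12l\omega_\lambda''(l\xi)\Phi_{yy}a\in\Sy^{\nu+1}.
\]
Along the rays, $\omega_\lambda''(\xi)\Phi_{yy}=\frac{d}{ds}\log|\partial_\eta y|-V_y$. Hence
$\mathcal{T}_1\varrho=0$ has a solution for which $|s|^{1/2}\varrho$ is a positive smooth function of
$(hs,\eta)$, equal to $1$ at $hs=0$. Let
\begin{equation}\label{def:a}
a_1^0=\epsilon\varrho A(\eta)e^{i\Theta},\qquad
\Theta=\epsilon^2|A|^2\int_{-1}^s\frac{\varrho^2\xi^4}{\Delta_2},\qquad
a_2^0=-\frac{i\xi^2(a_1^0)^2}{2\Delta_2},
\end{equation}
where we integrate along the rays. Then $a_1^0\in\Sy^{1/2}$, $a_2^0\in\Sy^1$ and
\[
i\Delta_2a_2^0=\tfrac12\xi^2(a_1^0)^2,\qquad\mathcal{T}_1a_1^0+2\xi^2a_2^0\overline{a_1^0}=0.
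\]
Let $b$ be given by Lemma~\ref{lem:mean} for $f=-\xi^2|a_1^0|^2$. The error in \eqref{E:pulse} then takes
the form $\partial_y(r_0+2\operatorname{Re}\sum_{l\geq1}r_le^{il\Phi})$, where
\begin{equation}\label{I:errors}
r_1\in\Sy^{\mu+1},\qquad r_l\in\Sy^{\mu+1/2}\quad\text{for $l\geq2$},\qquad r_0\in\NN^{\mu+1/2}
\end{equation}
and $\mu=3/4$.

Assuming \eqref{I:errors} for some $\mu\geq3/4$, we raise $\mu$ by $1/4$ in three steps. First we add
$ir_l/\Delta_l$ to $a_l$ for $l\geq2$. Apart from errors of the improved orders, this removes these $r_l$
and changes $r_1$ within its class.

Second, we add $a=\varrho e^{i\Theta}z$ to $a_1$, and $-i\xi^2a_1^0a/\Delta_2$ to $a_2$. This removes $r_1$,
provided that
\[
\dot z-i\epsilon^2\frac{\varrho^2\xi^4}{\Delta_2}(|A|^2z+A^2\bar z)=-\frac{e^{-i\Theta}r_1}{\varrho}
\]
along the rays. The real linear map $z\mapsto i(|A|^2z+A^2\bar z)$ is constant along each ray, and its
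square is zero. The fundamental matrix therefore grows at most logarithmically. Since $\mu>1/2$, the
solution that vanishes at the earliest time gives $a\in\Sy^\mu$. Apart from errors of the improved orders,
this step changes only $r_0$, and within its class. Indeed, the additional errors in the first harmonic have
order at least $\min(\mu+5/4,2\mu+1/2)=\mu+5/4$, by \eqref{I:mean}. Those in the higher harmonics have order
at least $\min(\mu+3/4,2\mu)=\mu+3/4$.

Third, we remove $r_0$ by Lemma~\ref{lem:mean}. The new errors in the harmonics lie in $\Sy^{\mu+5/4}$, by
\eqref{I:mean}, and the new $r_0$ lies in $\NN^{\mu+3/2}$. This completes the induction.

The bounds are uniform in $\lambda$. By induction, every local limit of a coefficient as $\lambda\to0$
solves the corresponding equation for $\lambda=0$ with the same decay, and such a solution is unique. This
proves the convergence. The last assertion follows from the orders of the corrections, and from Duhamel's
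formula in $\dot H^{-1/2}$ for the corrections to $b$.
\end{proof}

The pulse decays only like $|s|^{-1/2}$. The next lemma shows that perturbations of it nevertheless grow
at most like a power of $|s|$. Let $\Pi$ be a multiplier with a real and even symbol in
$C_c^\infty(\R\setminus\{0\})$.

\begin{lemma}\label{lem:stability}
Let $n=4$ or $10$, and let $\|\cdot\|$ denote the norm of $\XX^n$. Assume that $w$ solves \eqref{E:pulse}
up to an error $f$, and that $w+v$ solves it exactly. Let
\[
\mathfrak{a}=\|w\|_{W^{n+3,\infty}}\qquad\text{and}\qquad\mathfrak{b}=\|w-\Pi w\|_{W^{n+3,\infty}}.
\]
If $\mathfrak{a}$ is sufficiently small, then there is $\mathcal{E}(s)$ such that
$\frac12\|v\|^2\leq\mathcal{E}\leq2\|v\|^2$ and
\[
\mathcal{E}'\leq C(h+\mathfrak{a}^2+\mathfrak{b}+\|v\|+\|f\|)\mathcal{E}+C\|f\|\mathcal{E}^{1/2}.
\]
\end{lemma}

\begin{proof}
We call a multiplier $q$ admissible if $|\partial^jq(\xi)|\leq C_jp(\xi)^{1/2}|\xi|^{-j}$ for all $j$. For
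such $q$,
\begin{equation}\label{I:q}
\|Z\partial_yqv-q\partial_y(Zv)\|_2\leq C\|Z_y\|_{W^{n+2,\infty}}\|v\|,\qquad
\|v\partial_yqv-q(vv_y)\|_2\leq C\|v\|^2.
\end{equation}
The latter is the standard commutator estimate in $H^n$ at high frequencies, and it is immediate at low
frequencies. For the former we split $Z=Z^{j}_{lo}+Z^j_{hi}$ at the frequency $2^{j-4}$. The terms
$[Z^j_{lo},q\partial_y]v_j$ are almost orthogonal, and bounded by $C\|Z_y\|_\infty p(2^j)^{1/2}\|v_j\|_2$.
The sum $\sum Z^j_{hi}\partial_yqv_j$ is a bilinear expression in $(Z_y,qv)$ whose symbol satisfies the
Mikhlin condition. Such an operator maps $L^\infty\times L^2$ to $L^2$ by the Coifman--Meyer theorem
\cite{CM}. Lastly, the $i$-th piece of $q\partial_y(Z^j_{hi}v_j)$ is bounded by
$C2^{-|i-j|/2}\|Z_y\|_{W^{n+2,\infty}}p(2^j)^{1/2}\|v_j\|_2$.

We apply \eqref{I:q} with $q=p^{1/2}$ and $Z=V+w-\Pi w$. Up to terms that the lemma allows,
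\begin{equation}\label{E:cubic}
\frac{d}{ds}\|v\|^2=2\int(\Pi w)\,v\,\partial_ypv~dy.
\end{equation}
This is a trilinear form in $(\Pi w,v,v)$, with frequencies $\xi_0+\xi_1+\xi_2=0$ and $|\xi_0|\asymp1$. Its
symbol is $i(\xi_1p(\xi_1)+\xi_2p(\xi_2))$. By symmetry we may multiply the symbol by
$1+\zeta(\xi_1)-\zeta(\xi_2)$, where $\zeta$ is a cutoff to a small neighborhood of zero. It then vanishes
for $\xi_2$ near zero. We write it as $i\langle\xi_2\rangle^n\nu(\xi_0,\xi_1)$. Since $\xi p(\xi)$ is odd,
\[
|\partial_{\xi_0}^i\partial_{\xi_1}^j\nu|\leq C\langle\xi_1\rangle^n|\xi_1|^{-j}.
\]
The frequencies $|\xi_1|\leq2\lambda$ contribute at most
$C\lambda^{1/2}\mathfrak{a}\|v\|^2\leq Ch\|v\|^2$, and we cut them off smoothly.

Let $\Omega=\sum_{j=0}^2\omega_\lambda(\xi_j)$. Since $m$ is decreasing,
\[
\omega(a)+\omega(b)-\omega(a+b)\geq a(m(a)-m(2a))\qquad\text{for $0<a\leq b$}.
\]
Hence $|\Omega|\geq c\min(|\xi_1|,1)^\alpha$ on the remaining support. Because $\alpha\leq1/2$, the symbol
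$\nu/\Omega$ and its derivatives in $\xi_0$ are admissible in $\xi_1$. Let $B$ be the trilinear form with the
symbol $\langle\xi_2\rangle^n\nu/\Omega$. Taking the Fourier transform in $\xi_0$, after a cutoff, we may write
\[
B=\iint(\Pi w)(y+a)\,(q_av)(y)\,(\langle\partial_y\rangle^nv)(y)~dyda,
\]
where $q_a$ is admissible, with constants that decay rapidly in $a$. In particular
$|B|\leq C\mathfrak{a}\|v\|^2$. Let $\mathcal{E}=\|v\|^2+B$.

We apply $\partial_s+(V+w+v)\partial_y+\LL_\lambda$ to each of the three factors. For the first, the
equation for $w$ shows that the result is bounded in $L^\infty$ by
$C\langle a\rangle(\|f\|+\mathfrak{a}(h+\mathfrak{a}+\|v\|))$. For the others, \eqref{I:q} shows that it is
bounded in $L^2$ by $C(h+\mathfrak{a}+\|v\|)\|v\|+C\|f\|$. The transport terms combine to give the factor
$(V+w+v)_y$. The terms with $\LL_\lambda$ multiply the symbol of $B$ by $-i\Omega$, and they cancel
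\eqref{E:cubic}. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pulse}]
We take the symbol of $\Pi$ equal to $1$ near the values of $\pm\xi$ on the beam.

First let $\lambda=0$. For $w=w^6$ we have $\mathfrak{a}^2+\mathfrak{b}\leq C\epsilon/|s|$ and
$\|f\|\leq C\epsilon|s|^{-5}$. We solve \eqref{E:pulse} with the datum $w^6$ at the time $s_0$. If
$\epsilon$ is small, then Lemma~\ref{lem:stability} and a continuity argument show that the solution stays
within $C\epsilon|s|^{-4}$ of $w^6$ in $\XX^{10}$ for $s_0\leq s\leq-1$. Letting $s_0\to-\infty$ along a
sequence, we obtain a solution $W$ on $(-\infty,-1]$ with the same bound. It extends to $s=0$, with
$\|W\|_{H^{10}}\leq C\epsilon$. Since $|y|\asymp|s|$ on the beam, \eqref{I:mean} implies that
\begin{equation}\label{I:local}
|W|+|W_y|\leq C\epsilon\langle s\rangle^{-6/5}\qquad\text{for $|y|\leq1$}.
\end{equation}

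We next apply Lemma~\ref{lem:stability} with $n=4$, $w=W$ and $f=0$. For small $\epsilon$, the coefficient
$C(\mathfrak{a}^2+\mathfrak{b})$ is at most $1/|s|$. Hence $W$ is the only solution in $H^{10}$ that differs
from $w^6$ by $O(|s|^{-4})$ in $\XX^4$ as $s\to-\infty$.

As $\epsilon\to0$, every local limit of $W/\epsilon$ solves the linear equation and satisfies \eqref{E:far}.
Thus $W/\epsilon\to W^{lin}$ locally, together with the derivatives in $y$ up to second order. By
\eqref{I:local}, a characteristic $y_0$ of $W$ that tends to zero as $s\to-\infty$ satisfies
$|y_0|\leq C\epsilon$. By \eqref{I:linear} and dominated convergence, we may therefore fix $\epsilon$,
depending only on $\alpha$, so that
\begin{equation}\label{I:gain}
\int_{-\infty}^0\Psi(-W_y(y_0(s),s))~ds\geq2\epsilon
\end{equation}
for every such characteristic.

\

Now let $\lambda>0$. For $w=w^\mu$ and $|s|$ large, depending on $\mu$, we have
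$\mathfrak{a}^2+\mathfrak{b}\leq C/|s|$. Here $C$ is determined by \eqref{def:a}, and it does not depend on
$\mu$. We fix $\mu\geq6$ large compared with $C$ and with the constant in Lemma~\ref{lem:stability}. Let
$w_\lambda$ solve \eqref{E:pulse} with the datum $w^\mu$ at $s=-T/h$. Lemma~\ref{lem:stability} and a
continuity argument provide $S$, independent of $\lambda$, such that
\begin{equation}\label{I:close}
\|w_\lambda-w^\mu\|_{\XX^{10}}\leq C|s|^{-4}\qquad\text{for $-T/h\leq s\leq-S$}.
\end{equation}

Let $[-S,s_\lambda]$ be the largest such interval in $[-S,0]$ on which $w_\lambda$ exists and
$\|\partial_yw_\lambda\|_\infty\leq1+\sup\|W_y\|_\infty$. It is not empty if $S$ is large, and $w_\lambda$ is
bounded in $H^{10}$ on it. By \eqref{I:close}, Lemma~\ref{lem:wkb} and the uniqueness of $W$, every weak
limit of $w_\lambda$ as $\lambda\to0$ equals $W$. The $L^2$ norms converge as well. Indeed
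$\|w_\lambda\|_2$ varies by $O(h)$ on bounded intervals. At a distant time $s$, both $w_\lambda$ and $W$
differ by $O(|s|^{-1/5})$ in $L^2$ from their leading terms, and the leading term of $w_\lambda$ converges
to that of $W$. Hence the convergence is strong in $H^9$, uniformly on bounded intervals of $s\leq s_\lambda$.
In particular $s_\lambda=0$ for small $\lambda$. The solution $\widetilde U$ thus exists on $[0,T]$, and
\[
\|\widetilde U(0)-U(0)\|_*\leq C\lambda^{\sigma+1/2}+C\|w^\mu(-T/h)\|_{W^{1,\infty}}\to0\qquad\text{as $\lambda\to0$}.
\]

\

Lastly, let $\widetilde X=X+\lambda y_\lambda$ be the characteristic of $\widetilde U$ that starts at $X(0)$.
Then $\dot y_\lambda=V+w_\lambda$ and $y_\lambda(-T/h)=0$. Note that $|V|\leq Ch|y|$, and that $w_\lambda$
satisfies \eqref{I:local} with a constant depending on $U$. Hence $|y_\lambda|\leq C|s|^{-1/5}$ for $|s|$
large. Along a subsequence, $y_\lambda$ converges locally uniformly to a characteristic $y_0$ as in
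\eqref{I:gain}. Moreover,
\[
\KK(\widetilde U,\widetilde X)=\int_{-T/h}^0\Psi\big(h\gamma-\partial_yw_\lambda(y_\lambda,s)+O(h\lambda)\big)~ds.
\]
For $|s|\geq S'$ we may omit $\partial_yw_\lambda$ at the cost of $C(S')^{-1/5}$. For $|s|\leq S'$ we may
omit $h\gamma$ at the cost of $ChS'$. Letting $\lambda\to0$ and then $S'\to\infty$, we deduce from
\eqref{I:gain} that the limit of $\KK(\widetilde U,\widetilde X)$ is at least $\KK(U,X)+2\epsilon$. This
proves the proposition with $\epsilon_*=\epsilon$, and it completes the proof of Theorem~\ref{thm:gentle}.
\end{proof}

\section{Proof of Theorem \ref{thm:energy}}\label{sec:energy}

We use the functionals of the previous section, with $w=u(t)$. By Duhamel's formula $u(t)$ remains in
$\dot H^{-\sigma/2}$, and both $M$ and $E$ are conserved. Let $Y=G+Q$. Since $E<0$,
Lemma~\ref{lem:virial} implies that
\[
F'\geq\tfrac16Y+2|E|\qquad\text{for all $t\in[0,T_*)$}.
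\]
Let $\theta=\alpha/(2-\alpha)$. We take $L^{2-\alpha}=M^2/Y$ in \eqref{I:F} and use \eqref{I:N} to obtain
$|F|\leq CM^{2\theta}Y^{1-\theta}$. Consequently $f=M^{-2\theta}|E|^{\theta-1}F$ satisfies
\[
f'\geq c\Big(\frac{|E|}{M^2}\Big)^\theta\big(1+|f|^{1/(1-\theta)}\big).
\]
Since $\int_\R(1+|f|^{1/(1-\theta)})^{-1}df$ is finite, it follows that $T_*\leq C(M^2/|E|)^\theta$. The
solution breaks by Lemma~\ref{lem:bounded} and the remark before it. This completes the proof.

\end{document}
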